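\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{propn}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathcal V}
\newcommand{\TT}{\mathcal T}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\tu}{\widetilde u}
\newcommand{\tw}{\widetilde w}

\begin{document}
\title{Sharp Bounds for Simultaneous Polynomial Recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_\ell\in\Z[n]$ be non-zero polynomials, of arbitrary degrees, with a common root modulo every integer. We prove that if $N\geq\exp(C/\eps)$, then for each $A\subseteq\{1,\dots,N\}$ there is an $n\in\N$ with $P_i(n)\neq0$ and
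\[\frac{|A\cap(A+P_i(n))|}{N}>\left(\frac{|A|}{N}\right)^2-\eps\]
for every $i$. Lyall and Magyar obtained this with a tower-type bound, for polynomials of equal degree without constant term. We also show that the bound $\exp(C/\eps)$ is best possible, apart from the value of $C$, whenever one of the polynomials is non-linear.
\end{abstract}
\maketitle

\setlength{\parskip}{4pt}

\section{Introduction.}

\subsection{Background}
A random set $A\subseteq[1,N]$ of density $\alpha$ meets a short translate of itself in about $\alpha^2N$ points. The recurrence theorems of Khintchine and Furstenberg imply that every set does almost as well for some shift, and that the shift can be taken from the values of a polynomial vanishing at $0$. For several polynomials at once, the following quantitative result is known.

\begin{thm}[Lyall and Magyar \cite{LM}]\label{old}
Suppose that $P_1,\dots,P_\ell\in\Z[n]$ vanish at $0$ and all have the same degree. If $N$ exceeds a tower of $2$'s of height $O(\eps^{-2})$, then each $A\subseteq[1,N]$ admits an $n\in\N$ with
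\begin{equation}\label{goal}
\frac{|A\cap(A+P_i(n))|}{N}>\left(\frac{|A|}{N}\right)^2-\eps\qquad\text{for all }1\leq i\leq\ell.
\end{equation}
\end{thm}

Lyall and Magyar expected this bound to be far from the truth, and they left open the quantitative problem for unequal degrees, already for the pair $n,n^2$. For a single polynomial they obtained the bound $\exp\exp(C\eps^{-1}\log\eps^{-1})$ in \cite{LM2}. For special single polynomials more follows from van der Corput polynomials with non-negative coefficients. The construction of Slijep\v cevi\'c \cite{Sl} gives $\exp(C\eps^{-3})$ for the squares, and that of Nin\v cevi\'c and Slijep\v cevi\'c \cite{NS} gives $\exp(C\eps^{-k})$ for odd polynomials of degree $k$. Shao and Wang \cite{SW} proved a double exponential bound for the related problem of one popular polynomial progression with distinct degrees.

Simultaneous popular differences in $\F_p$ have recently been studied by Conlon, Dong and Hong \cite{CDH}, Shao and Zhang \cite{SZ}, and Guo and Guo \cite{GG}. The last paper treats linearly independent polynomials for $p\geq\exp(C/\eps)$. It relies on the equidistribution of polynomial configurations in $\F_p$, which fails in $[1,N]$ because of the major arcs.

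\subsection{Statement of Main Results}
As in \cite{BLL}, we call $P_1,\dots,P_\ell$ \emph{jointly intersective} if they have a common root modulo every positive integer. Taking $A$ to consist of the multiples of a fixed integer shows that this condition is necessary for (\ref{goal}) to be soluble for all $\eps$. We need no other hypothesis.

\begin{thm}\label{main}
Let $P_1,\dots,P_\ell\in\Z[n]$ be non-zero, jointly intersective and of degree at most $k$. There is a constant $C=C(P_1,\dots,P_\ell)$ such that, if $0<\eps\leq1/2$, $N\geq\exp(C/\eps)$ and $A\subseteq[1,N]$, then (\ref{goal}) holds for at least $e^{-C/\eps}N^{1/k}$ values of $n\in\N$ at which no $P_i$ vanishes.
\end{thm}

A single non-linear polynomial already forces a bound of this size.

\begin{thm}\label{lower}
Let $P\in\Z[n]$ have degree at least $2$. There is a constant $c=c(P)>0$ such that, if $0<\eps\leq c$ and $\eps^{-4}\leq N\leq\exp(c/\eps)$, then some $A\subseteq[1,N]$ satisfies
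\[\frac{|A\cap(A+P(n))|}{N}\leq\left(\frac{|A|}{N}\right)^2-\eps\qquad\text{whenever }P(n)\neq0.\]
\end{thm}

Thus the best error term in (\ref{goal}) has order exactly $1/\log N$, for every jointly intersective family with a non-linear member. By contrast, the density needed merely to make $A\cap(A+n^2)$ non-empty is far smaller than $1/\log N$, see \cite{GS,FL}. Purely linear families behave differently (Remark \ref{linear}), and we do not determine the true order for them.

Theorem \ref{main} is deduced from a statement about positive definite functions.

\begin{thm}\label{pd}
Let $P_1,\dots,P_\ell$ be as in Theorem \ref{main}. There is a constant $C=C(P_1,\dots,P_\ell)$ with the following property. If $0<\eps\leq1/2$, $M\geq\exp(C/\eps)$, and $\varphi_1,\dots,\varphi_\ell$ are real positive definite functions on $\Z$ with $\varphi_i(0)\leq1$, then at least $e^{-C/\eps}M$ integers $n\in[1,M]$ satisfy
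\begin{equation}\label{good}
\varphi_i(P_i(n))>-\eps\qquad\text{for all }1\leq i\leq\ell.
\end{equation}
\end{thm}

Applied to $\varphi_i(h)=\mu(A\cap T^{-h}A)-\mu(A)^2$, this bounds the return time in the ergodic result \cite[Theorem 1.1]{LM} by $\exp(C/\eps)$, uniformly in the system. It also settles the order of the van der Corput constant with non-negative coefficients.

\begin{cor}\label{vdc}
Let $P$ be intersective of degree at least $2$. Consider the everywhere non-negative functions
\[a_0+\sum_{n\geq1,\ 0<|P(n)|\leq N}a_n\cos(2\pi P(n)\theta)\]
whose coefficients are non-negative and have sum $1$. For large $N$, the least possible $a_0$ lies between $c/\log N$ and $C/\log N$, where $c,C>0$ depend only on $P$.
\end{cor}

The lower bound here is due to Ruzsa for the squares (see \cite{Sl}) and is in \cite{NS} for odd powers. The upper bounds in those papers are $(\log N)^{-1/3}$ and $(\log N)^{-1/k}$.

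\subsection{An outline of the paper}
Section \ref{upper} reduces Theorems \ref{main} and \ref{pd} to one estimate. The $\ell$ conditions in (\ref{good}) are merged into a single positive definite test function, using the polynomials behind Newman's rational approximation of $|x|$ \cite{New}. This way of combining threshold conditions goes back to Beigel, Reingold and Spielman \cite{BRS}, and Narang and Tang \cite{NT} have recently used related polynomials for Schrijver numbers of graphs. We average the test function over a progression whose modulus is partly chosen by an energy increment and partly random. Averaging over moduli in order to offset Gauss sums is the idea of \cite{Sl,NS}. Independent random prime factors are used for this in \cite{FL,FLMMR}.

The main work is in Section \ref{errorsec}. The spectral measure of the test function is a convolution of mass $\exp(O(\log^2\eps^{-1}))$, and treating all primes up to that size directly would give a double exponential bound. We show by sampling that a large prime in the denominator of a sum of frequencies can almost always be read off from one summand, and that each summand accounts for at most one prime. It follows that the primes beyond $C\eps^{-2}$ are harmless.

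Theorem \ref{lower} and Corollary \ref{vdc} are proved in Section \ref{lowersec}. Two appendices derive the number theoretic input from classical results.

\subsection{Notational convention}
We write $e(y)=e^{2\pi iy}$ and $L=\log(1/\eps)$. The constants $c,C$, and those implied by $O$ and $\ll$, depend only on the polynomials and may vary between occurrences. The symbol $o(1)$ refers to $\eps\to0$. The letter $p$ denotes a prime, and $\|\nu\|$ is the total mass of a measure $\nu$.

\section{The proof of Theorems \ref{main} and \ref{pd}}\label{upper}

\subsection{Proof that Theorem \ref{pd} implies Theorem \ref{main}}
View $A$ inside $\Z/N\Z$ and put
\[\varphi(h)=\sum_{\xi\neq0}|\widehat{1_A}(\xi)|^2e(\xi h/N),\qquad\widehat{1_A}(\xi)=\frac1N\sum_{x\in A}e(-x\xi/N).\]
This function is real and positive definite, with $\varphi(0)\leq1$. In the integers we have $|A\cap(A+h)|/N\geq(|A|/N)^2+\varphi(h)-|h|/N$. Apply Theorem \ref{pd} with $\eps/2$ and $M=c(\eps N)^{1/k}$, where $c$ is chosen so that $|P_i(n)|\leq\eps N/2$ on $[1,M]$. Then discard the at most $k\ell$ roots of the $P_i$. \qed

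In proving Theorem \ref{pd} we may take $k\geq2$ and $\eps$ small, and we may normalize so that $\varphi_i(0)=1$. Then $\varphi_i(h)=\int e(\theta h)\,d\mu_i(\theta)$ for a symmetric probability measure $\mu_i$ on $[-1/2,1/2]$. Only finitely many values of $\varphi_i$ are involved, so after halving $\eps$ and approximating we may assume that $\mu_i$ has finite support.

\subsection{A test function}
Let
\[\Phi(y)=\prod_{0\leq j\leq\log_2(1/\eps)}\Bigl(1+\frac{y}{2^j\eps}\Bigr)^{2\ell},\qquad\Phi_0(y)=\frac{\Phi(y)+\Phi(-y)}2.\]
For all real $y$ we have
\begin{equation}\label{even}
0\leq\Phi(y)\leq\Phi(|y|)\leq2\Phi_0(y).
\end{equation}
If $-1\leq y\leq-\eps$, then $|y|/(2^j\eps)\in[1,2]$ for some $j$, so $\Phi(y)\leq9^{-\ell}\Phi(|y|)$. Since $(2/9)^\ell<1/4$, the function
\[F(n)=\prod_{i=1}^\ell\Phi\bigl(\varphi_i(P_i(n))\bigr)-\frac14\prod_{i=1}^\ell\Phi_0\bigl(\varphi_i(P_i(n))\bigr)\]
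can be positive only if $n$ satisfies (\ref{good}).

Let $\VV$ be the real span of $P_1,\dots,P_\ell$, and regard $\mu_i$ as a measure on $\VV$ through $\theta\mapsto\theta P_i$. Index the linear factors of $\prod_i\Phi(y_i)$, with multiplicity, by a set $\TT$. Each $t\in\TT$ has an index $i(t)$ and a level $j(t)$. There are $2\ell^2$ factors on each level, so $|\TT|\ll L$. Put
\[\sigma_t=\delta_0+(2^{j(t)}\eps)^{-1}\mu_{i(t)},\qquad m_t=\|\sigma_t\|\leq2^{1-j(t)}/\eps,\]
where $\delta_0$ is the unit mass at $0$. Let $\nu$ be the convolution of all the $\sigma_t$. Let $\nu_0$ consist of the terms in its expansion which have even degree in every $\mu_i$. Then
\begin{equation}\label{spec}
F(n)=\int e(f(n))\,d(\nu-\tfrac14\nu_0)(f),
\end{equation}
and we have $0\leq\nu_0\leq\nu$, $\nu(\{0\})\geq1$ and $\|\nu\|\leq\exp(O(L^2))$.

\begin{rem}\label{linear}
If $P_i(n)=c_in$ for all $i$, then (\ref{spec}) gives $\sum_{1\leq a,b\leq M}F(a-b)\geq\frac34M^2$ for $M\in\N$. The diagonal contributes at most $M\|\nu\|$, so (\ref{good}) has a solution with $1\leq n\leq\exp(O(L^2))$; compare \cite{NT}. Hence Theorem \ref{lower} does not extend to linear families.
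\end{rem}

\subsection{Heights and exponential sums}
By compactness the $P_i$ have a common root $z=(z_p)$ in $\prod_p\Z_p$, where $\Z_p$ denotes the $p$-adic integers. When the constant terms vanish one may take $z=0$. The set $\VV_\Q$ of elements of $\VV$ with rational coefficients is the rational span of the $P_i$, so its members vanish at $z$. In particular $1\notin\VV$. Therefore, for $f=\sum_{j=0}^kc_jn^j\in\VV$,
\[\|f\|_X=\sum_{j=1}^k|c_j|X^j\]
defines a norm, and $|c_0|\ll\|f\|_1$. It follows that for $1\leq n\leq X'\leq X$ we have
\begin{equation}\label{norm}
|f(n)|\ll\|f\|_{X'}\leq(X'/X)\|f\|_X.
\end{equation}
Let $S_{q,X}(f)$ be the average of $e(f(n))$ over the $n\in[1,X]$ with $n\equiv z\pmod q$. For a large constant $C_0=C_0(k)$, define a multiplicative function $g$ by
\[g(p)=\min(1,C_0p^{-1/2}),\qquad g(p^a)=\min\bigl(1,C_0p^{-\max(1,a/k)}\bigr)\quad(a\geq2).\]
The following facts are proved in Appendix \ref{appA}.

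\begin{propn}\label{nt}
Each $f\in\VV_\Q$ has a \emph{height} $h(f)\in\N$ such that $f$ is integer valued on the class $z\bmod q$ if and only if $h(f)\mid q$. Write $h_q(f)=h(f)/\gcd(h(f),q)$. For $f,f'\in\VV_\Q$:
\begin{itemize}
\item[(i)] $h_q(f\pm f')$ divides the least common multiple of $h_q(f)$ and $h_q(f')$, and it is divisible by each prime dividing exactly one of them;
\item[(ii)] $k!\,h(f)^kf$ has integer coefficients;
\item[(iii)] the mean of $e(f(n))$ over the class $z\bmod q$ has modulus at most $g(h_q(f))$.
\end{itemize}
Moreover, for any $f\in\VV$:
\begin{itemize}
\item[(iv)] if $0<\delta\leq1/2$, $X\geq(q/\delta)^C$ and $|S_{q,X}(f)|\geq\delta$, then $f=f_0+f_1$ with $f_0\in\VV_\Q$, $h_q(f_0)\leq\delta^{-C}$ and $\|f_1\|_X\leq\delta^{-C}$.
\end{itemize}
\end{propn}

\subsection{The choice of progression}
Let $\Ga$ be a large constant depending on the polynomials. Implied constants will not depend on $\Ga$, and $\eps$ is taken small in terms of $\Ga$. Set
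\begin{gather*}
T=\eps^{-1}L^{-3},\qquad p_0=(T/L)^2,\qquad p_1=(\Ga/\eps)^2,\\
\eta=\exp(-L^{5/2}),\qquad H=2^{\lceil L^3\rceil},\qquad R=\exp(\Ga^3/\eps),
\end{gather*}
and assume $M\geq R^\Ga$. Note that $\eta\|\nu\|=o(1)$ and $\eta^{-1}=H^{o(1)}$.

Let $s$ be a random squarefree integer, containing each prime $p$ independently with probability
\[\rho_p=\Ga p^{-1/2}(p_1/p)^{1/4}\quad\text{if }p_0<p\leq p_1,\qquad\rho_p=0\quad\text{otherwise}.\]
Chebyshev's estimate gives $\sum\rho_p\log p\ll\Ga^2/\eps$. Hence $\E s^{1/L}\leq\exp(O(\Ga^2/\eps L))$, and Markov's inequality gives $\PP(s>R)\leq\eta$. Define multiplicative functions
\[u(r)=\PP(r\mid s),\qquad w(r)=\E\,g\bigl(r/\gcd(r,s)\bigr).\]
Then $u\leq w\leq1$ and $w(p^a)=(1-\rho_p)g(p^a)+\rho_pg(p^{a-1})$. Since $\rho_p\leq p^{-1/3}$, we have $w(p^a)\leq2C_0p^{-a/3k}$ and so $w(r)\ll r^{-1/4k}$. In particular $w(r)\leq\eta$ for $r>H$. Since also $\rho_p\leq\Ga^{3/2}\eps L^6$, we have
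\begin{equation}\label{wsum}
\sum_{a\geq1}w(p^a)\leq\eps L^7,\qquad\sum_{a\geq2}w(p^a)\leq\eps^{3/2}\qquad(p>p_0).
\end{equation}

Now put
\[\MM(q,X)=\{f_0+f_1\in\VV:f_0\in\VV_\Q,\ h(f_0)\mid q,\ \|f_1\|_X\leq1\}\]
and $\La(q,X)=\E\,\nu(\MM(qs,X))$, so that $1\leq\La(q,X)\leq\|\nu\|$. Fix $q\in\N$ and $X_0\in\{M,M/2,M/4,\dots\}$ maximizing $\La(q,X_0)(X_0/q)^{1/T}$, and write $\La=\La(q,X_0)$. Comparison with the pair $(1,M)$ gives $qM/X_0\leq\|\nu\|^T\leq e^{1/\eps}$. Maximality also gives
\begin{equation}\label{stable}
\La(qb,X_0/H^a)\leq(bH^a)^{1/T}\La\qquad(a,b\in\N).
\end{equation}
From now on $X_1=X_0/H$ and $X=X_0/H^2$. Then $q\leq R$ and $X/H\geq R^{\Ga-1}$. Proposition \ref{nt}(ii) therefore shows that
\begin{equation}\label{sep}
f_0\in\VV_\Q,\quad h_q(f_0)\leq R^4,\quad\|f_0\|_X\leq R\qquad\Longrightarrow\qquad f_0=0.
\end{equation}

Call $f\in\VV$ \emph{major} if $f=f_0+f_1$ with $f_0\in\VV_\Q$, $h_q(f_0)\leq H$ and $\|f_1\|_X\leq1$. This decomposition is unique by (\ref{sep}), and we put $r(f)=h_q(f_0)$. A condition such as $p\mid r(f)$ is understood to include the requirement that $f$ is major. For major $f$ define
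\[\tw(f)=w(r(f)),\qquad\tu(f)=u(r(f))\,1_{\|f_1\|_{X_0}\leq1},\]
and let both functions vanish elsewhere.

\subsection{Proof of Theorem \ref{pd}}
The theorem follows from two lemmas.

\begin{lem}[Main term estimate]\label{MT}
We have $\int\tu\,d\nu\geq\La-o(1)$, and for every $f\in\VV$
\[\bigl|\E\,1_{s\leq R}\,S_{qs,X_1}(f)-\tu(f)\bigr|\leq\tw(f)-\tu(f)+O(\eta).\]
\end{lem}

\begin{lem}[Error term estimate]\label{ET}
We have $\int\tw\,d\nu\leq\frac32\La$.
\end{lem}

Indeed, as $\frac34\nu\leq\nu-\frac14\nu_0\leq\nu$, they give
\[\E\,1_{s\leq R}\int S_{qs,X_1}\,d(\nu-\tfrac14\nu_0)\geq\frac74\int\tu\,d\nu-\int\tw\,d\nu-o(1)\geq\frac15.\]
By (\ref{spec}), there is thus an $s\leq R$ for which $F$ has average at least $1/5$ over the $n\in[1,X_1]$ with $n\equiv z\pmod{qs}$. Since $F\leq\|\nu\|$, it is positive at no fewer than $X_1/(10qs\|\nu\|)\geq M/R^2$ of these $n$. This proves the theorem. \qed

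\begin{proof}[Proof of Lemma \ref{MT}]
By (\ref{sep}), $f$ has at most one decomposition $f_0+f_1$ with $f_0\in\VV_\Q$, $r=h_q(f_0)\leq R^2$ and $\|f_1\|_X\leq1$. Let $s\leq R$. If there is no such decomposition, then $|S_{qs,X_1}(f)|\leq\eta$ by Proposition \ref{nt}(iv) and (\ref{norm}).

Suppose there is one. Then $e(f_0(n))$ has period $R^{O(1)}$, and the derivative of $f_1$ is $O(H^k/X_1)$ on $[1,X_1]$. Splitting the progression into complete periods and using Proposition \ref{nt}(iii), we obtain
\[|S_{qs,X_1}(f)|\leq g\bigl(r/\gcd(r,s)\bigr)+O(\eta).\]
If moreover $r\mid s$ and $\|f_1\|_{X_0}\leq1$, then $S_{qs,X_1}(f)=1+O(\eta)$ by (\ref{norm}). Averaging over $s$ gives the second assertion, because $\PP(s>R)\leq\eta$, and $w(r)\leq\eta$ when $r>H$.

Finally, for $s\leq R$ we have $f\in\MM(qs,X_0)$ only if the decomposition exists, $r\mid s$ and $\|f_1\|_{X_0}\leq1$. Hence $\PP(f\in\MM(qs,X_0))\leq\tu(f)+2\eta$, and integration gives the first assertion.
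\end{proof}

\section{The proof of Lemma \ref{ET}}\label{errorsec}

In this section we put
\[B=\exp(L^{1/3}),\qquad n_0=\lfloor L^{1/4}\rfloor,\]
and we write $y\lessapprox y'$ for $y\leq\exp(O(L^{0.3}))\,y'$. Such a loss is smaller than any fixed positive power of $B$.

For $I\subseteq\TT$ let $\Omega_I=\prod_{t\in I}\operatorname{supp}\sigma_t$, with the product measure $\sigma_I$. For $x\in\Omega_I$ write $\Sigma x=\sum_{t\in I}x_t$. Thus $\nu$ is the image of $\sigma_\TT$ under $\Sigma$. The \emph{marginals} of a function $Y$ on $\Omega_I$ are the functions
\[Y^J(x)=\int Y(x_J,y)\,d\sigma_{I\setminus J}(y)\qquad(J\subseteq I).\]
Note that $Y^J$ depends only on $x_J=(x_t)_{t\in J}$.

\subsection{Sampling}
A \emph{sample} on $I$ with sizes $(K_t)$ consists of $K_t$ points drawn from $\sigma_t/m_t$ for each $t\in I$, all independently. We say that $x\in\Omega_I$ is \emph{sampled} if each $x_t$ is among the points drawn for $t$. Put $\kappa_J=\prod_{t\in J}m_t/K_t$.

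\begin{lem}\label{sample}
For any functions $G,Y\geq0$ on $\Omega_I$,
\[\E\max_{x\ \mathrm{sampled}}G(x)\geq\int_{Y>0}\frac{G\,Y}{Y^*}\,d\sigma_I,\qquad\text{where }Y^*=\sum_{J\subseteq I}\kappa_JY^J.\]
\end{lem}

\begin{proof}
List the sampled points as $x^\alpha$, with $\alpha\in\prod_t[1,K_t]$, and let $Z=\kappa_I\sum_\alpha Y(x^\alpha)$. The maximum is at least $\kappa_I\sum_\alpha G(x^\alpha)Y(x^\alpha)/Z$, where $0/0=0$. The expectation of this is $\int_{Y>0}G(x)Y(x)\,\E(Z^{-1}\mid x^\alpha=x)\,d\sigma_I(x)$ for any fixed $\alpha$. Sorting the indices in $Z$ by the set $J$ on which they agree with $\alpha$ gives $\E(Z\mid x^\alpha=x)\leq Y^*(x)$. Now apply Jensen's inequality.
\end{proof}

A sample is \emph{standard} if $K_t=\lfloor\eps^{-1}L^{-14}\rfloor$ for all $t$. In that case $m_t/K_t\leq4L^{14}2^{-j(t)}$, so $\prod_t(1+ym_t/K_t)\leq\exp(O(\log^2(yL)))$ for $y\geq1$. Taking $y=1$, and then $y=\exp(cL^{1/4})$ with $c$ small, we get
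\begin{equation}\label{kappa}
\sum_{J\subseteq\TT}\kappa_J\lessapprox1,\qquad\sum_{|J|>n_0}\kappa_J\leq\exp(-cL^{1/2})\leq B^{-4}.
\end{equation}
In particular, if every marginal of $Y$ is $\lessapprox1$, then for a standard sample
\begin{equation}\label{hit}
\PP\bigl(Y(x)>0\text{ for some sampled }x\bigr)\gtrapprox\int Y\,d\sigma_I.
\end{equation}

\subsection{Counting primes}
Let $Q,U,U'\subseteq\VV$ be finite. A \emph{relation} is a choice of $v\in U$, of $v'\in U'$, of a sum $y$ of at most $2|\TT|$ elements of $Q\cup(-Q)$, and of $f_0\in\VV_\Q$, such that
\[h_q(f_0)\leq H^2\qquad\text{and}\qquad\|v+v'+y-f_0\|_X\leq2.\]
The primes of the relation are those dividing $h_q(f_0)$. Let $\Pi(Q,U,U')$ be the set of primes of all relations.

\begin{lem}\label{count}
If $|Q|\leq\eps^{-1}L^{-12}$ and $|U|+|U'|\leq\eps^{-2}$, then
\[|\Pi(Q,U,U')|\ll L^3(|U|+|U'|)+\eps^{-1}L^{-7}.\]
\end{lem}

\begin{proof}
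Put $D=\eps^{-1}L^{-12}$. Choose a maximal sequence of relations, each having a prime that no earlier one has. A relation has $O(L^3)$ primes, so it suffices to show that the length of the sequence is at most $2(|U|+|U'|)+CDL^2$. Suppose it is longer.

Regard the relations as edges $vv'$ of a bipartite multigraph on disjoint copies of $U$ and $U'$. A multigraph with $m$ vertices and at least $2m$ edges has a subgraph of minimum degree at least $3$, and hence a cycle of length $O(\log m)$. If $C$ is large we can therefore extract $\lceil4DL\rceil$ edge-disjoint cycles of length $O(L)$.

In the alternating sum of $v+v'+y$ around a cycle the terms $v,v'$ cancel. What remains is a combination of the elements of $Q$ with integer coefficients $O(L^2)$. Sums over subsets of the cycles thus take at most $(3/\eps)^D<2^{4DL}$ values, and two of them coincide. This gives a non-empty signed sum of $O(DL^2)$ distinct relations in which the terms $v+v'+y$ add up to zero.

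Let $f_0^*$ be the corresponding signed sum of the $f_0$. Then $\|f_0^*\|_X\leq R$ and $h_q(f_0^*)\leq\exp(O(DL^5))\leq R$, so $f_0^*=0$ by (\ref{sep}). But the last relation involved has a prime that the others lack. By Proposition \ref{nt}(i) this prime divides $h_q(f_0^*)$, a contradiction.
\end{proof}

Let $Q$ consist of all the points drawn in two independent standard samples on $\TT$. Call $p$ \emph{cheap} if
\[p\leq p_0\qquad\text{or}\qquad\PP\bigl(p\in\Pi(Q,\{0\},\{0\})\bigr)\geq\eps^{1/4},\]
and \emph{costly} otherwise. By Lemma \ref{count} there are $O(\eps^{-5/4})$ cheap primes above $p_0$, and they are at most $H^2$. Hence
\[\sum_{p\text{ cheap}}p^{-1/2}\log p\ll p_0^{1/2}=T/L.\]

Let $s'$ be a random integer, independent of $s$ and composed of cheap primes, with independent exponents satisfying $\PP(p^a\mid s')=g(p^a)$. Then
\begin{equation}\label{sprime}
\E(s')^{1/T}=\prod_{p\text{ cheap}}\Bigl(1+O\Bigl(\frac{\log p}{Tp^{1/2}}\Bigr)\Bigr)=1+o(1),
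\end{equation}
and so $\PP(s'>R)\leq\eta$. If $r'$ is composed of cheap primes and $r''$ of costly ones, then
\begin{equation}\label{div}
\PP(r'r''\mid ss')=w(r')u(r'').
\end{equation}

\subsection{Translates of the major arcs}

\begin{lem}\label{trans}
Let $I\subseteq\TT$ and $\tau\in\VV$.
\begin{itemize}
\item[(i)] For each positive integer $b\leq H$,
\[\int\PP\bigl(\tau+\Sigma x\in\MM(qbss',X)\bigr)\,d\sigma_I(x)\ll\La.\]
\item[(ii)] If $d$ is a product of $a$ distinct costly primes, where $a\in\{1,2\}$, then
\[\int\tw(\tau+\Sigma x)\,1_{d\mid r(\tau+\Sigma x)}\,d\sigma_I(x)\lessapprox\eps^a\La.\]
\end{itemize}
\end{lem}

\begin{proof}
(i) The event $\max(s,s')>R$ contributes $o(1)$. Fix $s,s'\leq R$ and put
\[q'=qbss',\qquad m=\lceil L^3\rceil,\qquad\KK(f)=|S_{q',X/\sqrt H}(f)|^{2m}.\]
By (\ref{norm}) we have $\KK\geq1/2$ on $\MM(q',X)$. By Proposition \ref{nt}(iv) with $\delta=1/2$, there is a fixed integer $q_0\ll1$ such that $\KK\leq4^{-m}\leq\eta$ outside $\MM(q_0q',X/H)$.

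Write $f[\mathbf n]=\sum_{a=1}^m(f(n_a)-f(n_a'))$, where the $n_a,n_a'$ are independent and uniform on the progression defining $\KK$. Then $\KK(f)=\E_{\mathbf n}e(f[\mathbf n])$. With $y_i=\varphi_i(P_i[\mathbf n])$, we find from (\ref{even}) that
\begin{align*}
\int\KK(\tau+\Sigma x)\,d\sigma_I&=\E_{\mathbf n}\,e(\tau[\mathbf n])\prod_{t\in I}\Bigl(1+\frac{y_{i(t)}}{2^{j(t)}\eps}\Bigr)\\
&\leq\E_{\mathbf n}\prod_{i=1}^\ell\Phi(|y_i|)\leq2^\ell\int\KK\,d\nu_0\leq2^\ell\int\KK\,d\nu.
\end{align*}
Thus the set of $x$ with $\tau+\Sigma x\in\MM(q',X)$ has measure $\ll\nu(\MM(q_0q',X/H))$. Average over $s$ using (\ref{stable}), and then over $s'$ using (\ref{sprime}).

(ii) Let $b\leq H$ be composed of costly primes. Put $Y_b(x)=w(r/b)$ if $\tau+\Sigma x$ is major and $b$ is the costly part of $r=r(\tau+\Sigma x)$, and $Y_b(x)=0$ otherwise. By (\ref{div}), $Y_b$ is at most the integrand in (i). As (i) holds for all $I$ and $\tau$, every marginal of $Y_b$ is $O(\La)$.

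Let $Q$ be the set of points of a standard sample on $I$, and let $\Pi=\Pi(Q,\{\tau\},\{0\})$. By (\ref{hit}),
\[\int Y_b\,d\sigma_I\lessapprox\La\,\PP(\text{all prime factors of $b$ lie in }\Pi).\]
Multiply by $w(b)$ and sum over the multiples $b$ of $d$. By (\ref{wsum}) the result is $\lessapprox\La(\eps L^7)^a\,\E(1+\eps L^7)^{|\Pi|}$. The last expectation is $O(1)$ by Lemma \ref{count}.
\end{proof}

\subsection{Labelling the summands}
For a costly prime $p$ and $x\in\Omega_\TT$ let
\[Y_p(x)=(\eps\La)^{-1}\,\tw(\Sigma x)\,1_{p\mid r(\Sigma x)}.\]
By Lemma \ref{trans}(ii), every marginal of $Y_p$ is $\lessapprox1$. Say that $J\subseteq\TT$ is \emph{heavy} for $(x,p)$ if
\[|J|\leq n_0\qquad\text{and}\qquad Y_p^J(x)\geq B^{-4(n_0+1-|J|)}.\]
This depends on $x$ only through $x_J$, and it implies $Y_p^J(x)\geq\eps^{o(1)}$. If $\{t\}$ is heavy for $(x,p)$, we call $p$ a \emph{label} of the coordinate $x_t$.

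\begin{lem}\label{unique}
The empty set is never heavy. For each $t$, every $x_t\in\operatorname{supp}\sigma_t$ has at most one label.
\end{lem}

\begin{proof}
Suppose that $\emptyset$ is heavy for $p$. By (\ref{hit}), with probability at least $\eps^{o(1)}$ a standard sample contains an $x$ with $p\mid r(\Sigma x)$. Then $p$ is cheap, a contradiction.

Suppose that $x_t$ has distinct labels $p,p'$. Fix this coordinate, and consider $Y_p$ and $Y_{p'}1_{p\nmid r(\Sigma x)}$ as functions of the others. Both have marginals $\lessapprox1$. Both also have integral at least $\eps^{o(1)}$, because by Lemma \ref{trans}(ii) the condition $p\nmid r(\Sigma x)$ removes only $\lessapprox\eps$.

Apply (\ref{hit}) to two independent standard samples. With probability at least $\eps^{o(1)}$, they extend $x_t$ to points $x$ and $x'$ with major sums such that $p\mid r(\Sigma x)$ and $p\nmid r(\Sigma x')$. The term $x_t$ cancels in $\Sigma x-\Sigma x'$. This difference therefore gives a relation among the points drawn, and $p$ is one of its primes by Proposition \ref{nt}(i). Again $p$ is cheap, a contradiction.
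\end{proof}

Write $\pi_t(x_t)$ for the label of $x_t$, when there is one. Call $x\in\Omega_\TT$ \emph{regular} if $\Sigma x$ is major and every costly prime factor of $r(\Sigma x)$ is the label of some coordinate of $x$.

\begin{lem}\label{irregular}
The points that are not regular contribute $o(\La)$ to $\int\tw(\Sigma x)\,d\sigma_\TT$.
\end{lem}

\begin{proof}
For costly $p$ let $\mathcal B_p$ be the set of $x$ such that no singleton is heavy for $(x,p)$. It suffices to prove that
\begin{equation}\label{want}
\sum_p\int_{\mathcal B_p}Y_p\,d\sigma_\TT\lessapprox B^{-2}\eps^{-1}.
\end{equation}
By Lemma \ref{unique}, for $x\in\mathcal B_p$ either no set is heavy, or there is an inclusion-minimal heavy set with at least two elements.

\emph{No heavy set.} For such $x$ we have $Y_p^J(x)\leq B^{-4}$ whenever $|J|\leq n_0$. By (\ref{kappa}), $Y_p^*(x)\lessapprox B^{-4}$ for a standard sample. Lemma \ref{sample} with $G=1_{Y_p>0}$ shows that the integral of $Y_p$ over these $x$ is
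\[\lessapprox B^{-4}\,\PP\bigl(p\mid r(\Sigma x)\text{ for some sampled }x\bigr).\]
By Lemma \ref{count}, the sum over $p$ is $\lessapprox B^{-4}\eps^{-1}$.

\emph{A minimal heavy set $J$ with $|J|\geq2$.} There are at most $(|\TT|+1)^{n_0}\lessapprox1$ possibilities for $J$, so we may fix one. Let $G_p$ be the function on $\Omega_J$ that equals $Y_p^J$ where $J$ is a minimal heavy set for $p$, and vanishes elsewhere. The contribution to (\ref{want}) is at most $\sum_p\int G_p\,d\sigma_J$.

Take a sample on $\TT$ with $K_t=\lceil B^2/\eps\rceil$ for two fixed elements $t$ of $J$, and with the standard size for all other $t$. For these sizes $\kappa_J\lessapprox B^{-4}$, and (\ref{kappa}) still holds. Where $G_p>0$, minimality gives $Y_p^{J'}\leq B^{-4}Y_p^J$ for every $J'\subsetneq J$, and therefore
\[\sum_{J'\subseteq J}\kappa_{J'}Y_p^{J'}\lessapprox B^{-4}Y_p^J.\]
Lemma \ref{sample} on $\Omega_J$, with $Y=Y_p^J$ and $G=G_p$, now yields
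\[\E\max_{x_J\ \mathrm{sampled}}G_p(x_J)\gtrapprox B^4\int G_p\,d\sigma_J.\]
Condition on the sample on $J$, and let $x_J$ attain the maximum. The sample on $\TT\setminus J$ is standard. By (\ref{hit}), applied to $Y_p(x_J,\cdot)$, it extends $x_J$ to a point with $Y_p>0$ with probability $\gtrapprox Y_p^J(x_J)\geq G_p(x_J)$. Hence
\[\PP\bigl(p\mid r(\Sigma x)\text{ for some sampled }x\bigr)\gtrapprox B^4\int G_p\,d\sigma_J.\]
Apply Lemma \ref{count}, taking for $U,U'$ the two long lists and for $Q$ the remaining points. It shows that the sum of the left side over $p$ is $\lessapprox B^2/\eps$. This proves (\ref{want}).
\end{proof}

\subsection{Proof of Lemma \ref{ET}}
For $t\in\TT$ put $\beta_t=C_02^{-j(t)/4}/\Ga$, so that $\beta=\sum_t\beta_t\ll1/\Ga$. For costly $p$ and $a\geq1$ define
\[g_t(p^a)=\begin{cases}0&\text{if $a=1$ and }p\leq2^{-j(t)}p_1,\\ w(p^a)-u(p^a)&\text{otherwise.}\end{cases}\]
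In the first case $w(p)\leq\rho_p+g(p)\leq(1+\beta_t)\rho_p$, by the choice of $\rho_p$. So in all cases
\begin{equation}\label{split}
w(p^a)\leq(1+\beta_t)\bigl(u(p^a)+g_t(p^a)\bigr).
\end{equation}
Moreover $g_t(p)\leq C_02^{j(t)/2}\eps/\Ga$. With (\ref{wsum}) and $m_t\leq2^{1-j(t)}/\eps$, this gives
\begin{equation}\label{small}
m_t\sum_{a\geq1}g_t(p^a)\leq4\beta_t.
\end{equation}

Let $x$ be regular and $r=r(\Sigma x)$. For each costly $p\mid r$ choose a $t$ with $\pi_t(x_t)=p$. These indices are distinct, by Lemma \ref{unique}. Apply (\ref{split}), with the chosen index, to each costly prime power exactly dividing $r$, and expand the product. In a given term, let $b$ be the product of the prime powers at which $g_t$ is selected. The factors $u(p^a)$ and the cheap part of $w(r)$ multiply to $\PP(r/b\mid ss')$, by (\ref{div}). Consequently
\[\tw(\Sigma x)\leq e^\beta\sum_J\ \sum_{(a_t)\in\N^J}\ \prod_{t\in J}g_t\bigl(\pi_t(x_t)^{a_t}\bigr)\,1_{b\leq H}\,\PP\bigl(\Sigma x\in\MM(qbss',X)\bigr).\]
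Here $J$ runs over the sets of coordinates that have labels, and $b=\prod_{t\in J}\pi_t(x_t)^{a_t}$.

Integrate the right side over all of $\Omega_\TT$. By (\ref{stable}) and (\ref{sprime}), the term $J=\emptyset$ of the sum gives
\[\E\,\nu(\MM(qss',X))\leq(1+o(1))\La.\]
For $J\neq\emptyset$, note that $b$ and the factors $g_t$ depend only on $x_J$ and $(a_t)$. We integrate first over the coordinates outside $J$, using Lemma \ref{trans}(i) with $\tau=\Sigma x_J$. We then sum over $(a_t)$ and integrate over $x_J$, using (\ref{small}). The result is $\ll\La\prod_{t\in J}4\beta_t$. Adding the contribution from Lemma \ref{irregular}, we conclude that
\[\int\tw\,d\nu\leq e^\beta\bigl(1+O(e^{4\beta}-1)+o(1)\bigr)\La.\]
This is at most $\frac32\La$ once $\Ga$ is large. \qed

\section{The proof of Theorem \ref{lower} and Corollary \ref{vdc}}\label{lowersec}

Let $P$ have degree $k\geq2$. Let $\mathcal P$ be the set of primes $p\equiv1\pmod{2k}$ modulo which the leading coefficient of $P$ is a non-zero $k$th power. It contains all large primes that split completely in a fixed number field. The prime ideal theorem therefore gives $|\mathcal P\cap(Q,2Q]|\gg Q/\log Q$ for large real $Q$. The next result is proved in Appendix \ref{appB}.

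\begin{propn}\label{omit}
For large $p\in\mathcal P$, the set $E_p=\F_p\setminus(P(\F_p)\cup-P(\F_p))$ satisfies $|E_p|\gg p$, and $\sum_{t\in E_p}e(bt/p)\ll p^{1/2}$ whenever $p\nmid b$.
\end{propn}

\subsection{A positive definite obstruction}
For a small constant $c_1>0$ let
\[\psi_p(h)=1_{p\mid h}-\frac1p+\frac{c_1}{\sqrt p}\Bigl(1_{E_p}(h)-\frac{|E_p|}p\Bigr).\]
As $E_p=-E_p$, Proposition \ref{omit} shows that $\psi_p(h)=\sum_{b=1}^{p-1}\lambda_{p,b}\,e(bh/p)$ with $0\leq\lambda_{p,b}\leq2/p$. It also gives $\psi_p(P(n))\leq1_{p\mid P(n)}-cp^{-1/2}$.

Let $\psi$ be the average of $\psi_p$ over $p\in\mathcal P\cap(Q,2Q]$. It is real and positive definite, with $\psi(0)\leq2$. A non-zero integer $h$ has at most $\log|h|/\log Q$ prime factors above $Q$. Hence, for a suitable $c_2>0$,
\begin{equation}\label{psi}
\psi(P(n))\leq-c_2Q^{-1/2}\qquad\text{whenever }0<|P(n)|\leq\exp(c_2Q^{1/2}).
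\end{equation}

\subsection{Proof of Theorem \ref{lower}}
Choose $Q$ so that $c_2Q^{-1/2}=200\eps$, and let $\eps^{-4}\leq N\leq\exp(c_2Q^{1/2})$. Let $(G_x)_{1\leq x\leq N}$ be a centred Gaussian vector with covariance $\psi(x-y)$, and put $\alpha_x=(1+\sin G_x)/2$. Then $\E\alpha_x=1/2$. If $h=P(n)\neq0$ and $x,x+h\in[1,N]$, then (\ref{psi}) gives
\[\E\,\alpha_x\alpha_{x+h}=\tfrac14+\tfrac14e^{-\psi(0)}\sinh\psi(h)\leq\tfrac14-6\eps.\]

The frequencies $b/p$ of $\psi$ are $(2Q)^{-2}$-separated, and each has mass $O(Q^{-2}\log Q)$. By the large sieve \cite[Theorem 7.7]{IK}, the covariance matrix has operator norm $\ll(N+4Q^2)Q^{-2}\log Q\ll N\eps^4L$.

The averages $N^{-1}\sum_x\alpha_x$ and $N^{-1}\sum_x\alpha_x\alpha_{x+h}$, with all indices in $[1,N]$, are $O(N^{-1/2})$-Lipschitz functions of $G$. They are thus $O(\eps^2L^{1/2})$-Lipschitz functions of a standard Gaussian vector. By Gaussian concentration \cite[Theorem 5.6]{BLM}, each differs from its mean by more than $\eps$ with probability at most $2\exp(-c\eps^{-2}/L)=o(1/N)$. Fix a realization in which this happens for none of these averages, with $0<|h|<N$.

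Now place each $x$ in $A$ independently with probability $\alpha_x$. By the bounded differences inequality \cite[Theorem 6.2]{BLM}, replacing $\alpha$ by $1_A$ changes a given average by more than $\eps$ with probability at most $2\exp(-\eps^2N/2)=o(1/N)$. So some $A$ satisfies $|A|/N\geq1/2-2\eps$ and
\[\frac{|A\cap(A+P(n))|}N\leq\frac14-4\eps\qquad\text{whenever }0<|P(n)|<N.\]
The last inequality is trivial for $|P(n)|\geq N$. Since $(|A|/N)^2\geq1/4-2\eps$, the theorem follows. \qed

\subsection{Proof of Corollary \ref{vdc}}
For the lower bound, take $c_2Q^{1/2}=\log N$ and integrate the cosine polynomial against the spectral measure of $\psi$. By (\ref{psi}) this gives $0\leq2a_0-(1-a_0)c_2^2/\log N$.

For the upper bound, let $\eps=C/\log N$ with $C$ large. By Theorem \ref{pd}, every probability measure $\mu$ on the circle admits an $n\geq1$ with $0<|P(n)|\leq N$ and $\int\cos(2\pi P(n)\theta)\,d\mu>-\eps$. By the minimax theorem, some convex combination of these cosines is everywhere at least $-\eps$. Add $\eps$ and divide by $1+\eps$. \qed

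\appendix
\section{Exponential sums along the common root}\label{appA}

\begin{proof}[Proof of Proposition \ref{nt}]
A polynomial $f\in\VV_\Q$ is integer valued on $z\bmod q$ exactly when $f(z_p+q\Z_p)\subseteq\Z_p$ for all $p$. The condition at $p$ depends only on the exponent of $p$ in $q$, and is monotone in it. It holds for large exponents because $f(z_p)=0$, and it holds for all exponents when $p$ divides no denominator of $f$. This gives $h(f)$.

(i) The polynomial $f$ is integer valued on $z\bmod qr$ exactly when $h_q(f)\mid r$, which gives the first claim. The second follows by applying the first to $f=(f\pm f')\mp f'$, and symmetrically to $f'$.

(ii) If $n_*\equiv z\pmod{h(f)}$, then $f(n_*+h(f)m)$ is an integer valued polynomial in $m$. So $k!$ times it lies in $\Z[m]$, and we substitute back.

(iii) By the Chinese remainder theorem, the mean is a product over $p$ of normalized complete sums with phases $f(z_p+qx)$, $x\in\Z_p$. These phases have no constant term. Suppose that $p^a$ exactly divides $h_q(f)$. If $a=0$, the factor is $1$. Otherwise the phase is not integral on $p^{a-1}\Z_p$. It therefore equals $p^{-j}\Psi(x)$ with $j\geq a$, where $\Psi\in\Z_p[x]$ is non-constant modulo $p$.

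The factor is $O(p^{-j/k})$ by Hua's bound \cite[Theorem 7.1]{V}, and this suffices when $p\leq k$. Let $p>k$. For $j=1$ the factor is at most $(k-1)p^{-1/2}$ by Weil's bound. For $j\geq2$, averaging over shifts of $x$ by multiples of $p^{j-1}$ restricts $x$ to the roots of $\Psi'$ modulo $p$, so the factor is also at most $(k-1)/p$. In every case it is at most $g(p^j)\leq g(p^a)$.

(iv) Write the progression as $n=n_*+qm$ with $-q<n_*\leq0$ and $m\geq1$. By Weyl's inequality, in the form given in \cite[Appendix B]{LM}, there is an $r\leq\delta^{-C}$ such that, for $1\leq j\leq k$, the coefficient of $m^j$ in $f(n_*+qm)$ lies within $\delta^{-C}(X/q)^{-j}$ of a fraction $a_j/r$. Put
\[\Psi(n)=\sum_{j=1}^k\frac{a_j}r\Bigl(\frac{n-n_*}q\Bigr)^j.\]
The coefficients of $\Psi$ lie in $(rq^k)^{-1}\Z$. For $j\geq1$, the coefficient of $n^j$ in $f-\Psi$ is $O(\delta^{-C}X^{-j})$.

The vectors of non-constant coefficients of elements of $\VV$ form a subspace defined by finitely many fixed integer linear forms. At $\Psi$, each of these forms takes a value in $(rq^k)^{-1}\Z$ of size $O(\delta^{-C}/X)$. This value must be zero when $X$ exceeds a large power of $q/\delta$. So some $f_0\in\VV_\Q$ differs from $\Psi$ by a constant, and $\|f-f_0\|_X\ll\delta^{-C}$. Finally, $f_0$ is constant modulo $1$ on the class $z\bmod qr$, and it is integer valued on a subclass. Hence $h_q(f_0)\mid r$.
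\end{proof}

\section{Residues omitted by a polynomial}\label{appB}

\begin{proof}[Proof of Proposition \ref{omit}]
Write $t=y^k$. By Hensel's lemma and the definition of $\mathcal P$, there is a series $x(y)=\lambda y+\lambda_0+\lambda_1y^{-1}+\cdots$ over $\F_p$, with $\lambda\neq0$, such that $P(x(y))=t$. Let $\zeta\in\F_p$ have order $2k$. The $2k$ distinct series $x(\zeta^jy)$ are the roots of $(P(x)-t)(P(x)+t)$. The splitting field of this polynomial over $\F_p(t)$ thus lies in $\F_p((1/y))$, and so has constant field $\F_p$. Its degree is at most $k!^2$. For large $p$ it is tamely ramified over $O(1)$ points, so its genus is $O(1)$.

Since $k\geq2$, the substitution $y\mapsto\zeta^2y$ induces an element of the Galois group that fixes no root. By the Chebotarev theorem for function fields \cite[Proposition 6.4.8]{FJ}, at least $p/k!^2-O(p^{1/2})$ points $t\in\F_p$ have Frobenius conjugate to this element. All but $O(1)$ of them lie in $E_p$, so $|E_p|\gg p$.

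Next let $Z(t)$ be the number of pairs $(x,\omega)\in\F_p\times\{\pm1\}$ with $\omega P(x)=t$. Then $1_{E_p}=\prod_{j=1}^{2k}(1-Z/j)$. It therefore suffices to bound $\sum_tZ(t)^je(bt/p)$ for $0\leq j\leq2k$. For $j=0$ the sum vanishes. For $j\geq1$ it splits into $2^j$ sums of $e(bt/p)$ over the curves
\[\omega_1P(x_1)=\dots=\omega_jP(x_j)=t.\]
These curves have bounded degree, and on each component $t$ is a non-constant function of degree less than $p$. Under these conditions Bombieri's estimate \cite[Theorem 6]{Bom} bounds each sum by $O(p^{1/2})$.
\end{proof}

\end{document}
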